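# A Pathwise Eells–Sampson Theorem for the Geometric Stochastic Heat Equation

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove global existence for the harmonic map heat flow with rough multiplicative noise,

$$\partial_t u=\sum_{l=1}^d\nabla_{\partial_l u}\partial_l u+b(u)+\sigma_i(u)\,\xi_i,\qquad u\colon\mathbb R_+\times\mathbb T^d\to M,$$

when $M$ is a closed manifold of negative sectional curvature. The result is deterministic. It holds in every dimension $d$ and in the full subcritical regime, for every model that respects the chain rule, with bounds that are polynomial in the model. In particular, the equation of Bruned, Gabriel, Hairer and Zambotti for loops driven by space-time white noise generates a global stochastic flow on every such manifold. The proof needs no damping, comparison principle or invariant measure. Its main step shows that, in an $L^1$ sense, the singular terms are a small perturbation of the Dirichlet energy of the generalised gradient. In contrast with the theorem of Eells and Sampson, non-positive curvature is not sufficient.

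## Table of contents

1. Introduction
2. Geometric Models and Coherent Modelled Distributions
3. A Priori Estimates
4. The Stochastic Flow
5. Blow-up for Flat Targets

# 1. Introduction

The theory of regularity structures [Hai14] solves a singular SPDE for all initial conditions on a single event of full probability, but only up to a blow-up time. To obtain a stochastic flow, one has to exclude blow-up once the enhanced noise is fixed. Esquivel and Weber [EW26], building on [CDW26], did this for scalar equations

$$(\partial_t-\Delta)u=b(u)+\sigma(u)\,\xi \tag{1.1}$$

with a superlinear damping $b$, including the Allen-Cahn equation with space-time white noise. Esquivel and Schwarzfischer [ES26] treated (1.1) without damping in the full subcritical regime, and Sauer and Steele [SS26] extended this to the scalar generalised KPZ equation. The last two works rest on the comparison principle, which is not available for systems.

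The central system of this type is the geometric stochastic heat equation

$$\partial_t u=\sum_{l=1}^d\nabla_{\partial_l u}\partial_l u+b(u)+\sigma_i(u)\,\xi_i\quad\text{on}\quad\mathbb R_+\times\mathbb T^d. \tag{1.2}$$

Here $u$ takes values in a closed connected Riemannian manifold $M$, the vector fields $b,\sigma_1,\dots,\sigma_m$ are smooth, and the index $i$ is summed. In coordinates, (1.2) is a system of generalised KPZ equations. Its quadratic gradient term is critical for the $L^\infty$-norm, so the compactness of $M$ does not by itself prevent blow-up.

For $d=1$ and spatially regular noise the equation goes back to Funaki [Fun92]. For space-time white noise, a local solution theory was built by Bruned, Gabriel, Hairer and Zambotti, and global existence is part of their Conjecture 4.5 in [BGHZ22]. Martingale solutions were constructed with Dirichlet forms in [RWZZ20].

Without noise and drift, (1.2) is the harmonic map heat flow. By the theorem of Eells and Sampson [ES64], it is global in every dimension if $M$ has non-positive curvature. For spheres it can blow up [CD90]. In this work we ask how much of that theorem survives a singular noise.

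**Setting and Main Result**

We consider noises of parabolic regularity $\alpha-2$ with $\alpha\in(0,1)$, which is the whole singular subcritical range. We take $\alpha$ irrational to avoid integer homogeneities. For a solution to stay on $M$, the renormalisation must be compatible with changes of coordinates. We call such models *geometric* (Definition 2.1).

We write $\tilde M$ for the universal cover of $M$ and $\tilde u(t,\cdot)\colon\mathbb R^d\to\tilde M$ for a lift of $u$. Every continuous initial condition satisfies

$$\operatorname{dist}(\tilde u_0(x),\tilde u_0(y))\leqslant D_0+\ell\,|x-y|\qquad\forall x,y\in\mathbb R^d \tag{1.3}$$

for some $D_0,\ell\geqslant0$. If $u_0$ is null-homotopic one can take $\ell=0$.

**THEOREM 1.1.** *Assume that $M$ has strictly negative sectional curvature. Let $d\geqslant1$ and $0<\eta<\alpha<1$, and let $Z$ be a geometric model, periodic in space. Then for every $u_0\in C^\eta(\mathbb T^d,M)$ the solution of (1.2) exists for all times.*

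*More precisely, fix $T>0$, let $D_0,\ell$ be as in (1.3), and set*

$$E:=1+|||Z|||_T,\qquad R:=1+D_0+(\ell^2+E^{2/\alpha})\,T,$$

*with the model norm defined in (2.1). Then for all $t\in(0,T]$*

$$\sup_x\operatorname{dist}(\tilde u(t,x),\tilde u_0(x))\lesssim R,\qquad\|u(t)\|_{C^\alpha}\lesssim R^\alpha\,t^{-\alpha/2}+R\,E. \tag{1.4}$$

*The implicit constants depend only on $d,\alpha,M,b,\sigma$.*

No relation between $\sigma$ and the metric is assumed, and $\sigma$ may be degenerate. We are not aware of an earlier pathwise bound for the singular equation (1.2) with a curved target.

**Remark 1.2.** Like the main result of [EW26], Theorem 1.1 takes the model as given. Canonical lifts of smooth noises are geometric. So are their renormalisations by iterated covariant derivatives of the $\sigma_i$, and all limits of these (Lemma 2.2). For $(1+1)$-dimensional space-time white noise such a limit is constructed in [BGHZ22]. For the covariant counterterms in the full subcritical regime, see [BD24]. We do not construct new random models here.

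**Corollary 1.3.** *Let $M$ have strictly negative sectional curvature, let $d=1$, and let the $\xi_i$ be independent space-time white noises. Fix $\eta\in(0,\frac12)$. On one event of probability one, there are maps*

$$\varphi(s,t;\cdot)\colon C^\eta(\mathbb T,M)\to C^\eta(\mathbb T,M),\qquad s\leqslant t,$$

*with the following properties:*

*i. $t\mapsto\varphi(s,t;u_0)$ is the solution of (1.2), in the sense of [BGHZ22], started from $u_0$ at time $s$;*

*ii. $\varphi(s,s;\cdot)=\mathrm{Id}$ and $\varphi(r,t;\varphi(s,r;u_0))=\varphi(s,t;u_0)$ for all $s\leqslant r\leqslant t$ and all $u_0$;*

*iii. $\varphi(s,t;\cdot)$ is Lipschitz on bounded sets, and compact if $s<t$.*

*The flow is a perfect cocycle over the time shift of the model. For $s<t$, $\alpha<\frac12$ and bounded $B\subset C^\eta(\mathbb T,M)$, the random variable $\sup_{u_0\in B}\|\varphi(s,t;u_0)\|_{C^\alpha}$ has moments of all orders.*

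The hypothesis of Theorem 1.1 cannot be weakened to that of Eells and Sampson, even when the noise is barely singular.

**Proposition 1.4.** *Let $d=1$ and $\alpha\in(\frac23,1)$, and let $M$ be a flat two-dimensional torus. There are smooth vector fields $\sigma_1,\dots,\sigma_4$, a geometric model and a smooth initial condition for which the solution of (1.2) with $b=0$ blows up in finite time.*

**Remark 1.5.** The model in Proposition 1.4 is deterministic and is built to cause blow-up. It does not rule out Corollary 1.3 for other targets, and we leave that question open. We also do not obtain bounds that are uniform in time, and we do not address the invariant measure in [BGHZ22, Conjecture 4.5].

**Outline of the proof**

If the curvature is at most $-\nu^2$, the function $\Phi=\cosh(\nu\operatorname{dist}(\cdot,o))$ on $\tilde M$ satisfies $\operatorname{Hess}\Phi\geqslant\nu^2\Phi$. After smoothing, all its derivatives are bounded by multiples of $\Phi$. Composing a map with a convex function is a classical device for harmonic maps, see e.g. [HKW77]. Here it gives

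$$(\partial_t-\Delta)\Phi(\tilde u)\leqslant\Phi(\tilde u)\,(C-c\,|u'|^2)+\mathcal RG^\Phi.$$

The generalised gradient $u'$ is the coefficient of $\boldsymbol X$ in the modelled solution, and $G^\Phi$ collects the trees of negative homogeneity. Our main estimate, proved in Section 3.1 for an arbitrary closed target, is

$$|\langle\mathcal RG^\Phi,\psi_z^r\rangle|\lesssim E\,r^\alpha\;r^{-d-2}\int_{|z'-z|\leqslant Cr}\Phi(\tilde u)\,(r^{-2}+|u'|^2)\,\mathrm dz'\qquad\text{whenever }E\,r^\alpha\ll1. \tag{1.5}$$

The admissible scale $r$ depends on the model only. The solution may oscillate arbitrarily fast below that scale. Three ingredients lead to (1.5).

- The change of base point of $G^\Phi$ is at most linear in the remainder of the solution and at most quadratic in $u'$, with a small prefactor. This is Lemma 2.4, and it holds however many trees there are.
- The reconstruction and Schauder estimates are carried out in $L^1$. The quadratic term then becomes the dissipation, and not a superlinear power of a supremum norm.
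- A partition of unity on the target allows the weight $\Phi(\tilde u)$, although we have no control on its regularity as a function of space-time.

In Section 3.2 we absorb (1.5) into the dissipation and bound the distance travelled by the lift. In Section 3.3 we look at the scale $\|u'\|_\infty^{-1}$. There the solution is close to a classical harmonic map flow with a small forcing, and a coupling argument bounds $u'$.

**Comparison with [EW26], [ES26] and [SS26]**

Lemma 2.4 is a counterpart for systems with gradient nonlinearities of [EW26, Lemmas 2.5 and 2.9], which extend an estimate from [BCMW22]. The quadratic term in $u'$ is identified as the main obstruction in [CDW26, EW26]. There it is rewritten as a transport term and removed by the scalar maximum principle, whereas we pay for it with convexity. The works [ES26, SS26] trap the solution between solutions with constant initial data, which requires an ordered target.

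Reconstruction in $L^1$-based spaces is due to [HL17], see also [BL23]. We include short proofs of the local linear estimates that we need.

**Notation:** We write $\mathscr L=\partial_t-\Delta$ and $P_t$ for the heat kernel on $\mathbb R^d$. For $z=(t,x)$ we set $|z|=\max\{|t|^{1/2},|x|\}$. An increment $h$ is *backward* if its time component is non-positive. A *cylinder* is a set $Q=Q_r(z)=\{z+h\colon h\text{ backward},\ |h|\leqslant r\}$, and $kQ:=Q_{kr}(z)$.

The set $\mathcal B$ consists of the smooth functions supported in $\{|z|\leqslant1\}$ with $C^2$-norm at most one. The set $\mathcal B_-$ consists of those supported in $Q_1(0)$. The parabolic $L^1$-rescaling of $\psi$ to scale $s$ and centre $z$ is $\psi_z^s$. Periodic objects are regarded as defined on $\mathbb R^{1+d}$.

# 2. Geometric Models and Coherent Modelled Distributions

This section fixes the notion of solution. Its main result is Lemma 2.4, which contains all the algebra used in the paper.

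## 2.1. The regularity structure

**Trees:** We use the usual regularity structure for generalised KPZ systems [BHZ19, BGHZ22]. Its trees have one of the forms

$$\boldsymbol X^k\,\Xi_i\prod_j\mathcal I(\tau_j),\qquad\boldsymbol X^k\prod_j\mathcal I(\tau_j)\prod_{j=1}^{j_0}\mathcal I_{l_j}(\tau_j'),\quad j_0\leqslant2.$$

Here $\mathcal I_l=\partial_l\mathcal I$, $\mathcal I(\boldsymbol X^k)=0$ and $|\Xi_i|=\alpha-2$. We write $\boldsymbol X$ for the vector of spatial monomials and $\mathfrak C(\tau)$ for the number of noises in $\tau$. Then

$$|\tau|=\alpha\,\mathfrak C(\tau)+\mathfrak K(\tau)-2\qquad\text{for some }\mathfrak K(\tau)\in\mathbb N.$$

Let $T_-$ be the span of the trees of negative homogeneity and $\mathcal Q_-$ the projection onto it. These trees have $\mathfrak C\geqslant1$ and $\mathfrak K\leqslant1$. Since $\alpha$ is irrational, we can fix $\kappa\in(0,\alpha/2)$ such that $|\alpha c+k-2|>\kappa$ for all integers $c\geqslant1$ and $k\geqslant0$. We set $\gamma:=2-\kappa$.

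We use two standard facts.

- If $\mathcal I(\tau')$ or $\mathcal I_l(\tau')$ is a factor of $\tau$, then $|\tau|\geqslant|\tau'|+\alpha$.
- Every element $\Gamma$ of the structure group is multiplicative, commutes with $\partial_l$, fixes $\Xi_i$ and preserves $T_-$. For $a\in T_-$, the difference $\Gamma\mathcal Ia-\mathcal I\Gamma a$ lies in the span of $\mathbf 1$ and $\boldsymbol X$.

**Models:** All models $Z=(\Pi,\Gamma)$ are periodic in space and admissible [Hai14, Definition 5.9] for a non-anticipative truncation $K$ of the heat kernel supported in $\{|z|\leqslant\frac12\}$. Thus $\mathscr LK=\delta_0+\mathsf k$ with $\mathsf k$ smooth, and

$$\mathscr L\,\Pi_z\mathcal Ia=\Pi_za+\mathsf k*\Pi_za\qquad\text{for }a\in T_-.$$

We define $|||Z|||_T$ as the smallest $\epsilon\geqslant0$ such that

$$|\langle\Pi_z\tau,\psi_z^s\rangle|\leqslant\epsilon^{\mathfrak C(\tau)}s^{|\tau|},\qquad|\langle\boldsymbol X^k,\Gamma_{z'z}\mathcal I\tau\rangle|\leqslant\epsilon^{\mathfrak C(\tau)}|z-z'|^{|\tau|+2-|k|} \tag{2.1}$$

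for all trees $\tau\in T_-$, all $\psi\in\mathcal B$, and all $z,z'\in[-2,T+2]\times\mathbb R^d$ with $s,|z-z'|\leqslant1$.

With $E=1+|||Z|||_T$ and $a=\sum_\tau a_\tau\tau$ we set

$$\|a\|_s:=\sum_\tau|a_\tau|\,E^{\mathfrak C(\tau)}s^{|\tau|},\qquad\delta_s:=E\,s^\alpha.$$

This norm is submultiplicative. By induction over trees, (2.1) gives

$$\|\Gamma_{z'z}a\|_s\lesssim\|a\|_s\qquad\text{for }|z-z'|\leqslant s\leqslant1. \tag{2.2}$$

This holds on the span of any fixed finite set of products of $\boldsymbol X$, $\Xi_i$, $\mathcal I\tau$ and $\mathcal I_l\tau$ with $\tau\in T_-$. For $a\in T_-$ and $s\leqslant s'\leqslant1$ we also have

$$|\langle\Pi_za,\psi_z^s\rangle|\leqslant\|a\|_s,\qquad\|a\|_{s'}\leqslant\|a\|_s\leqslant(s'/s)^{2-\alpha}\|a\|_{s'}. \tag{2.3}$$

**Local solutions:** Consider a system in $\mathbb R^n$,

$$\mathscr Lu=A(u)[\nabla u,\nabla u]+b(u)+\sigma_i(u)\,\xi_i. \tag{2.4}$$

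The coefficients are smooth with bounded derivatives of all orders, $A(y)$ is symmetric and bilinear, and $A[\nabla u,\nabla u]:=\sum_lA[\partial_lu,\partial_lu]$.

By [Hai14, Theorem 7.8 and Proposition 7.11], for $u_0\in C^\eta$ with $\eta\in(0,\alpha)$ the corresponding fixed point problem has a unique maximal solution $U\in\mathcal D^{\gamma,\eta}$ on an interval $[0,T_*)$. We call $u=\mathcal RU$ the solution of (2.4). If $T_*<\infty$, then $\|u(t)\|_{C^\eta}$ is unbounded as $t\uparrow T_*$. On bounded sets of data $(u_0,Z)$ there is a common existence time, up to which the solution is bounded in $C^\eta$ and Lipschitz in the data.

## 2.2. Solutions with values in a manifold

For a smooth map $f$ on $\mathbb R^n$ we define

$$A^f:=Df\,A-D^2f,\qquad b^f:=Df\,b,\qquad\sigma_i^f:=Df\,\sigma_i.$$

A second set of coefficients $(\bar A,\bar b,\bar\sigma)$ is *$f$-related* to $(A,b,\sigma)$ on an open set $O$ if

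$$\bar A(f)[Df\,\cdot\,,Df\,\cdot\,]=A^f,\qquad\bar b(f)=b^f,\qquad\bar\sigma_i(f)=\sigma_i^f\qquad\text{on }O.$$

**DEFINITION 2.1.** *A model is geometric if, whenever two sets of coefficients are $f$-related on $O$, the map $f$ sends $O$-valued solutions of the first system to solutions of the second.*

For vector fields $X,Y$ on $\mathbb R^n$ we write $\nabla_XY=DY\,X+A[X,Y]$.

**LEMMA 2.2.** *Let $Z$ be a smooth model. Suppose that, for all coefficients, its solutions solve (2.4) classically with an added linear combination of iterated covariant derivatives of the $\sigma_i$. The weights in this combination may depend on $z$, but not on the coefficients. Then $Z$ is geometric. Moreover, limits of geometric models are geometric.*

**Proof.** Suppose that $\bar X(f)=Df\,X$ and $\bar Y(f)=Df\,Y$. Then $(\bar\nabla_{\bar X}\bar Y)(f)=Df\,\nabla_XY$, because the two terms containing $D^2f$ cancel. The first claim therefore follows from the classical chain rule. The second follows from the continuity of the solution in the model and the blow-up criterion. □

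We embed $M$ isometrically in $\mathbb R^n$, with second fundamental form $\mathrm{II}$. Let $\pi\colon\mathcal U\to M$ be the nearest point projection on a small tubular neighbourhood. For $y\in\mathcal U$, let $J(y)$ be the inverse of the restriction of $D\pi(y)$ to $T_{\pi y}M$. We extend $b$ and $\sigma_i$ to $\mathcal U$ as $J(y)b(\pi y)$ and $J(y)\sigma_i(\pi y)$, and we set

$$A(y):=J(y)\big(D^2\pi(y)-S(y)\big)-S(y),\qquad S(y):=\mathrm{II}(\pi y)[D\pi(y)\,\cdot\,,D\pi(y)\,\cdot\,].$$

This is well defined because $S(y)$ is the normal part of $D^2\pi(y)$. On vectors tangent to $M$ we have $A=-\mathrm{II}$, so that (2.4) restricts to (1.2). Since $D\pi\,S=0$, the extended coefficients are $\pi$-related to themselves on $\mathcal U$. We cut them off outside $\mathcal U$.

From now on $Z$ is geometric and $u_0$ takes values in $M$. As long as $u$ stays in $\mathcal U$, both $u$ and $\pi(u)$ solve (2.4) with the same data. Hence $u$ takes values in $M$ on $[0,T_*)$. This is what we mean by the solution of (1.2).

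Let $\iota\colon\tilde{\mathcal U}\to\mathcal U$ be the universal cover, with the flat metric and the local coordinates inherited from $\mathbb R^n$. It contains $\tilde M$.

## 2.3. A tame estimate

Let $N:=\lceil2/\alpha\rceil$. For $W=y\,\mathbf 1+p\cdot\boldsymbol X+\mathcal Ia$ with $a\in T_-^n$, and a smooth function $F$, we write

$$\hat F(W):=\sum_{j\leqslant N}\frac1{j!}D^jF(y)[(W-y\mathbf 1)^{\otimes j}].$$

We then define

$$\mathbf F^f(W):=\hat A^f(W)[\nabla W,\nabla W]+\hat\sigma_i^f(W)\,\Xi_i,\qquad\mathbf G^f(W):=\mathcal Q_-\mathbf F^f(W).$$

Terms with $j>N$ would not contribute to $\mathbf G^f$. We call $W$ *coherent* if $a=\mathbf G^{\mathrm{id}}(W)$. By the fixed point equation, at positive times

$$U(z)=u(z)\,\mathbf 1+u'(z)\cdot\boldsymbol X+\mathcal I\,\mathbf G^{\mathrm{id}}(U(z))$$

is coherent. This identity defines the generalised gradient $u'$, which is a continuous function.

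**LEMMA 2.3.** *For every smooth $f$ on $\tilde{\mathcal U}$ we have, on $(0,T_*)\times\mathbb R^d$,*

$$\mathscr Lf(\tilde u)=\mathcal RG^f+g^f,\qquad G^f:=\mathbf G^f(U),\qquad g^f:=A^f(\tilde u)[u',u']+b^f(\tilde u). \tag{2.5}$$

*Locally, $G^f$ belongs to $\mathcal D^\kappa$ and $g^f$ is $\kappa$-Hölder continuous.*

**Proof.** The statement is local and $u$ is continuous, so we may take $f$ to be compactly supported on $\mathbb R^n$. Apply Definition 2.1 to the map $y\mapsto(y,f(y))$ and the triangular system with coefficients $(A,A^f)$, $(b,b^f)$, $(\sigma,\sigma^f)$. The right-hand side of its last component, truncated at order $\kappa$, is $G^f+g^f\mathbf 1$. Both summands are in $\mathcal D^\kappa$, because $T_-$ and $\mathbf 1$ are invariant under the structure group. □

**LEMMA 2.4.** *Let $f$ be a smooth map on $\mathbb R^n$ whose derivatives of orders $1,\dots,N+3$ are bounded by $C_0$. Let $W,W'$ be coherent, with $\boldsymbol X$-coefficients $p,p'$. Let $|z-z'|\leqslant s\leqslant r$ with $\delta_r\leqslant1$. Write $\Gamma=\Gamma_{z'z}$ and*

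$$e:=|\langle\mathbf 1,W'-\Gamma W\rangle|+s\,|\langle\boldsymbol X,W'-\Gamma W\rangle|.$$

*Then*

$$s^2\|\mathbf G^f(W)\|_s\lesssim\delta_s\,(1+s|p|), \tag{2.6}$$

$$s^2\|\mathbf G^f(W')-\Gamma\mathbf G^f(W)\|_s\lesssim\delta_s\,e+\delta_r\Big(\frac sr\Big)^{2+\kappa}\big(1+r^2|p|^2+r^2|p'|^2\big). \tag{2.7}$$

*The constants depend on $C_0$, but not on $W$, $W'$ or the model.*

## 2.4. Proof of Lemma 2.4

For coherent $W$, the coefficient of a tree $\tau$ in $\mathbf F^f(W)$ is a homogeneous polynomial of degree $\mathfrak K(\tau)$ in $p$, with bounded coefficients. This follows by induction on $|\tau|$. Indeed, the coefficient of a symbol $\varsigma$ in $W$ then has degree $|\varsigma|-\alpha\mathfrak C(\varsigma)$. In $\nabla W$ it has degree $|\varsigma|-\alpha\mathfrak C(\varsigma)+1$, and degrees add under products.

Hence $\tau$ contributes at most $C\,\delta_s^{\mathfrak C(\tau)}(s|p|)^{\mathfrak K(\tau)}$ to $s^2\|\mathbf F^f(W)\|_s$. This proves (2.6).

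Write $\mathsf m=s(|p|+|p'|)$, and let $\mathsf R$ be the last term in (2.7). If $\mathsf m\geqslant1$, then (2.6) and (2.2) bound the left-hand side of (2.7) by $C\delta_s\mathsf m^2\lesssim\mathsf R$.

Assume now that $\mathsf m\leqslant1$. Then

$$\delta_s^c\,\mathsf m^k\lesssim\mathsf R\qquad\text{if }c\geqslant1\text{ and }\alpha c+k>2. \tag{2.8}$$

For $k>2$ the left-hand side is at most $\delta_s\mathsf m^2$. For $k\leqslant2$ it equals $\delta_r^c\,(s/r)^{\alpha c+k}(r|p|+r|p'|)^k$, and $\alpha c+k>2+\kappa$.

**Step 1: commuting $\Gamma$ with the nonlinearity.** Write $\tilde W:=\Gamma W=\tilde y\,\mathbf 1+\tilde p\cdot\boldsymbol X+\mathcal I\tilde a$, where $\tilde a=\Gamma a$. By (2.2) and (2.6),

$$|\tilde y-y|+s|\tilde p|\lesssim\mathsf m+\delta_s,\qquad s^2\|\tilde a\|_s\lesssim\delta_s.$$

Since $T_-$ is invariant, we have

$$\mathcal Q_-\Gamma\mathbf F^f(W)-\Gamma\mathbf G^f(W)=\mathcal Q_-\Gamma(1-\mathcal Q_-)\mathbf F^f(W).$$

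Polynomials do not contribute to the right-hand side. Every other tree there has $\mathfrak C\geqslant1$ and $\alpha\mathfrak C+\mathfrak K>2$. By (2.8), this difference is $O(\mathsf R)$ in the norm $s^2\|\cdot\|_s$.

By multiplicativity, $\Gamma\mathbf F^f(W)$ is given by the same formula as $\mathbf F^f(\tilde W)$, except that the Taylor polynomials are centred at $y$ and not at $\tilde y$. Moving the centre changes each of them by

$$\sum_{j\leqslant N}O(|\tilde y-y|^{N+1-j})\,(\tilde W-\tilde y\mathbf 1)^{\otimes j},$$

which has norm $O((\mathsf m+\delta_s)^{N+1})$. This error multiplies either $\Xi_i$ or $\nabla\tilde W\otimes\nabla\tilde W$. Its product with $\tilde p\otimes\tilde p$ is annihilated by $\mathcal Q_-$. The remaining factors have size $O(\delta_s)$ in the norm $s^2\|\cdot\|_s$. Since $\delta_s(\mathsf m+\delta_s)^{N+1}\lesssim\mathsf R$ by (2.8), we obtain

$$s^2\|\Gamma\mathbf G^f(W)-\mathbf G^f(\tilde W)\|_s\lesssim\mathsf R. \tag{2.9}$$

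**Step 2: a triangular Lipschitz bound.** Use the normalised variables $y$, $sp$ and $\bar a_\tau:=s^2\|\tau\|_s\,a_\tau$. The normalised coefficient of $\tau$ in $\mathbf G^f(W)$ is a finite sum of products of the following factors:

- a bounded Lipschitz function of $y$;
- entries of $sp$;
- variables $\bar a_{\tau'}$ with $|\tau'|<|\tau|$;
- a factor $\delta_s$, if $\tau$ has a noise at the root.

Each product contains a factor of one of the last two kinds, because $\mathfrak C(\tau)\geqslant1$. For both $W'$ and $\tilde W$ these factors are $O(\delta_s)$, and the others are $O(1)$. So the normalised coefficients of $\tau$ in $\mathbf G^f(W')$ and $\mathbf G^f(\tilde W)$ differ by at most

$$C\,\delta_s\,e+C\sum_{|\tau'|<|\tau|}s^2\|\tau'\|_s\,|a'_{\tau'}-\tilde a_{\tau'}|. \tag{2.10}$$

Take first $f=\mathrm{id}$. By coherence, $a'=\mathbf G^{\mathrm{id}}(W')$ and $\tilde a=\Gamma\mathbf G^{\mathrm{id}}(W)$. Thus (2.9), (2.10) and induction on $|\tau|$ give

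$$s^2\|a'-\tilde a\|_s\lesssim\delta_se+\mathsf R.$$

Inserting this into (2.10) for general $f$, and using (2.9) once more, proves (2.7). □

# 3. A Priori Estimates

In this section all space-time regions lie at times in $(0,T_*)\cap(0,T]$. On compact time intervals in this range all seminorms of the solution are finite. We use this fact only qualitatively.

## 3.1. Small scales estimates

No curvature assumption is made in this subsection. For a $T_-$-valued function $G$ and for $V=v\,\mathbf 1+v'\cdot\boldsymbol X+\mathcal IG$, with coefficients in a finite-dimensional normed space, we set

$$\omega_G(z,h):=\|G(z+h)-\Gamma_{z+h,z}G(z)\|_{|h|},$$

$$e_V(z,h):=|\langle\mathbf 1,V(z+h)-\Gamma_{z+h,z}V(z)\rangle|+|h|\,|\langle\boldsymbol X,V(z+h)-\Gamma_{z+h,z}V(z)\rangle|.$$

**DEFINITION 3.1.** *For $q\in\{1,\infty\}$ and a cylinder $Q$ of radius $r$, let $Q^h:=Q\cap(Q-h)$ and*

$$[G]_{q,Q}:=r^2\big\|\,\|G\|_r\big\|_{L^q(Q)}+\sup_h\,r^2\Big(\frac r{|h|}\Big)^\kappa\|\omega_G(\cdot,h)\|_{L^q(Q^h)},$$

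$$[\![V]\!]_{q,Q}:=\big\|\,\|V\|_r\big\|_{L^q(Q)}+\sup_h\Big(\frac r{|h|}\Big)^\gamma\|e_V(\cdot,h)\|_{L^q(Q^h)},$$

*where the suprema run over backward increments $h\neq0$.*

**THEOREM 3.2.** *Let $\Phi>0$ and $f$ be smooth on $\tilde{\mathcal U}$, with $|D\Phi|\leqslant C_0\Phi$ and $|D^kf|\leqslant C_0\Phi$ for $0\leqslant k\leqslant N+3$. There is $c>0$ such that, for $q\in\{1,\infty\}$ and every cylinder $Q$ of radius $r$ with $\delta_r\leqslant c$,*

$$[G^f]_{q,Q}\lesssim\delta_r\,\big\|\Phi(\tilde u)\,(1+r^2|u'|^2)\big\|_{L^q(200Q)}.$$

*Both $c$ and the implicit constant depend only on $C_0,d,\alpha,M,b,\sigma$.*

**COROLLARY 3.3.** *Suppose that $|D^k\Phi|\leqslant C_0\Phi$ for $k\leqslant N+3$. There are $c,C_1>0$ such that, for $\psi\in\mathcal B$ and $\delta_r\leqslant c$,*

$$|\langle\mathcal RG^\Phi,\psi_z^r\rangle|\lesssim\delta_r\,r^{-d-2}\int_{|z'-z|\leqslant C_1r}\Phi(\tilde u)\,(r^{-2}+|u'|^2)\,\mathrm dz'.$$

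We need two linear estimates, whose proofs are given in Section 3.5. In both, $Q$ has radius $r\leqslant10^{-3}$, and $G\in\mathcal D^\kappa$ is $T_-$-valued. The constants do not depend on the normed space in which the coefficients lie.

**LEMMA 3.4.** *For $0<s\leqslant4r$,*

$$r^2\Big\|\sup_{\psi\in\mathcal B_-}|\langle\mathcal RG-\Pi_zG(z),\psi_z^s\rangle|\Big\|_{L^q(z\in5Q)}\lesssim\Big(\frac sr\Big)^\kappa[G]_{q,100Q}.$$

Fix a smooth cut-off $\chi$, supported in $\{|z|\leqslant1\}$ and equal to one near the origin. Let $K_s(t,x):=\chi(s^{-2}t,s^{-1}x)P_t(x)$. Then $\mathscr LK_s=\delta_0-\phi_s$, where $\phi_s$ is a smooth non-anticipative approximation of the identity at scale $s$.

**LEMMA 3.5.** *Let $v$ be continuous and $g$ locally bounded, with $\mathscr Lv=\mathcal RG+g$. Then $v-\Pi_z\mathcal IG(z)$ has a spatial gradient $v'(z)$ at $z$, and $V:=v\,\mathbf 1+v'\cdot\boldsymbol X+\mathcal IG$ satisfies*

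$$[\![V]\!]_{q,Q}\lesssim[G]_{q,100Q}+\big\||v|+r^2|g|\big\|_{L^q(100Q)}. \tag{3.1}$$

*Moreover, $w:=v-K_r*\mathcal RG$ satisfies*

$$|v-w|+r\,|v'-\nabla w|+r^2\,|\mathscr Lw-g|\lesssim[G]_{\infty,100Q}\qquad\text{on }Q. \tag{3.2}$$

We write $V^f$ for the modelled distribution that Lemma 3.5 associates with (2.5). It is local in $f$, in the following sense. If $f=\iota$ near $\tilde u(z)$, then $V^f(z)=U(z)$. If $f$ is constant near $\tilde u(z)$, then $V^f(z)=f(\tilde u(z))\mathbf 1$.

**Proof of Theorem 3.2.**

**Step 1: localisation in the target.** Fix $\varrho>0$ so small that balls of radius $10\varrho$ centred on $\tilde M$ are Euclidean. Let $\{y_j\}$ be a maximal $\varrho$-separated subset of $\tilde M$, and let $B_j^k\subset\tilde{\mathcal U}$ be the open ball of radius $k\varrho$ around $y_j$. The balls $B_j^5$ have bounded overlap. We choose three families of cut-offs with uniformly bounded derivatives:

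- $\chi_j$, supported in $B_j^2$, with $\sum_j\chi_j=1$ near $\tilde M$;
- $\vartheta_j$, equal to one on $B_j^2$ and supported in $B_j^3$;
- $\theta_j$, equal to one on $B_j^4$ and supported in $B_j^5$.

Set $f_j:=(\theta_j\iota,\vartheta_j)$ and $\mathbf f:=(\Phi(y_j)f_j)_j$, with the $\ell^1$-norm in $j$. Only finitely many $j$ matter on a given cylinder. Finally, let $\mu_r:=\Phi(\tilde u)(1+r^2|u'|^2)$.

Let $F$ be supported in $B_j^2$, with $C^{N+3}$-norm at most one. Let $z$ and $z'=z+h$ lie in a cylinder of radius $r$ with $\delta_{2r}\leqslant1$, and put $s=|h|$. We claim that

$$s^2\omega_{G^F}(z,h)\lesssim\delta_s\,e_{V^{f_j}}(z,h)+\delta_r\Big(\frac sr\Big)^{2+\kappa}\sum_{\zeta\in\{z,z'\}}\mathbb 1_{\tilde u(\zeta)\in B_j^4}\,\big(1+r^2|u'(\zeta)|^2\big). \tag{3.3}$$

There are three cases.

- If neither $\tilde u(z)$ nor $\tilde u(z')$ lies in $B_j^2$, the left-hand side vanishes.
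- If both lie in $B_j^4$, then $V^{\theta_j\iota}=U$ at both points, and (3.3) is (2.7).
- Otherwise one of them, say $\tilde u(\zeta)$, lies in $B_j^2$ and the other lies outside $B_j^4$. Then $V^{\vartheta_j}$ equals $\mathbf 1$ at one point and $0$ at the other, so $e_{V^{f_j}}(z,h)\geqslant1$. By (2.6), the left-hand side is at most $C\delta_s(1+s^2|u'(\zeta)|^2)$, which again gives (3.3).

Decompose $f$ and each component of $\mathbf f$ with the partition $\{\chi_j\}$. The total $C^{N+3}$-norm of the pieces supported in $B_j^2$ is $O(\Phi(y_j))$, and $\Phi\sim\Phi(y_j)$ on $B_j^5$. Summing (3.3) over $j$ gives

$$s^2(\omega_{G^f}+\omega_{G^{\mathbf f}})(z,h)\lesssim\delta_s\,e_{V^{\mathbf f}}(z,h)+\delta_r\Big(\frac sr\Big)^{2+\kappa}\big(\mu_r(z)+\mu_r(z')\big).$$

Since $2\kappa<\alpha$, we have $\delta_s(r/s)^{2+\kappa}\lesssim\delta_r(r/s)^\gamma$. Together with (2.6), this yields

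$$[G^f]_{q,Q}+[G^{\mathbf f}]_{q,Q}\lesssim\delta_r\big([\![V^{\mathbf f}]\!]_{q,Q}+\|\mu_r\|_{L^q(Q)}\big) \tag{3.4}$$

for every cylinder $Q$ of radius $r$ with $\delta_{2r}\leqslant1$.

**Step 2: absorption.** We have $|\mathbf f(\tilde u)|+r^2|g^{\mathbf f}|\lesssim\mu_r$. Fix $Q$ as in the theorem, and call a cylinder $Q'$ admissible if $200Q'\subset200Q$. For such $Q'$, (3.1) and (3.4) give

$$[\![V^{\mathbf f}]\!]_{q,Q'}\lesssim\delta_r\,[\![V^{\mathbf f}]\!]_{q,100Q'}+\|\mu_r\|_{L^q(200Q)}. \tag{3.5}$$

We conclude with the covering argument of [Sim97]. Let $\Theta$ be the supremum of the left-hand side over admissible $Q'$. It is finite by (3.1), since $G^{\mathbf f}\in\mathcal D^\kappa$.

Let $Q'$ be admissible, with radius $r'$. Choose a bounded number of cylinders $Q_i$ of radius $r'/2$, with top centres in $100Q'$, such that the $\frac12Q_i$ cover $100Q'$. Each $Q_i$ is admissible. If $|h|\leqslant r'/4$, a pair $z,z+h$ in $100Q'$ lies in a common $Q_i$. For larger $h$ we use

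$$e_V(z,h)\lesssim\|V(z)\|_{r'}+\|V(z+h)\|_{r'}.$$

Therefore $[\![V^{\mathbf f}]\!]_{q,100Q'}\lesssim\Theta$. If $c$ is small, (3.5) gives $\Theta\lesssim\|\mu_r\|_{L^q(200Q)}$, and (3.4) concludes the proof. □

**Proof of Corollary 3.3.** Let $z_1:=z+(2r^2,0)$. For every $\zeta\in Q_r(z_1)$, the function $\psi_z^r$ is a bounded multiple of $\bar\psi_\zeta^{2r}$ for some $\bar\psi\in\mathcal B_-$. Split $\mathcal RG^\Phi$ into $\mathcal RG^\Phi-\Pi_\zeta G^\Phi(\zeta)$ and $\Pi_\zeta G^\Phi(\zeta)$, and average over $\zeta$. Lemma 3.4 and (2.3) give the bound $Cr^{-d-4}[G^\Phi]_{1,100Q_r(z_1)}$. Now apply Theorem 3.2 with $q=1$. □

## 3.2. Large scales estimates

We now assume that the sectional curvature is at most $-\nu^2<0$.

**THEOREM 3.6.** *Under (1.3), for all $t\in(0,T_*)\cap(0,T]$,*

$$\sup_x\operatorname{dist}(\tilde u(t,x),\tilde u_0(x))\leqslant D_0+C+C\,(\ell^2+E^{2/\alpha})\,t.$$

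Strict negativity of the curvature enters only through the following lemma, which is proved in Section 3.6.

**LEMMA 3.7.** *For every $o\in\tilde M$ there is a smooth $\Phi>0$ on $\tilde{\mathcal U}$ such that $|D^k\Phi|\lesssim\Phi$ for $k\leqslant N+3$, and*

$$\Phi(y)\sim e^{\nu\operatorname{dist}(y,o)},\qquad A^\Phi(y)[p,p]\leqslant-c\,\Phi(y)\,|p|^2\qquad\forall y\in\tilde M,\ p\in\mathbb R^n.$$

*The constants do not depend on $o$.*

Combining it with Corollary 3.3, we obtain a mean value inequality in which $u'$ no longer appears.

**LEMMA 3.8.** *Let $v:=\Phi(\tilde u)$. There is $c_2>0$ such that, for $0<s<t\leqslant s+c_2E^{-2/\alpha}$,*

$$v(t)\leqslant P_{t-s}*v(s)+CE\int_s^t\big((t-t')\wedge(t'-s)\big)^{\frac\alpha2-1}\,P_{2(t-t')}*v(t')\,\mathrm dt'.$$

**Proof.** Fix $x$. For $z'=(t',x')$ in the slab $(s,t)\times\mathbb R^d$, set

$$H(z'):=P_{t-t'}(x-x'),\qquad\rho(z'):=c_1\min\Big\{\sqrt{t'-s},\ \frac{t-t'}{\sqrt{t-t'}+|x-x'|}\Big\}.$$

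If $c_1$ is small, the ball of radius $C_1\rho(z')$ around $z'$ lies in the slab. On that ball, $\rho$ and $H$ vary by bounded factors, and $|\partial^kH|\lesssim\rho^{-|k|}H$, where $|k|$ is the parabolic degree.

We can therefore choose a Whitney partition of unity $\{\theta_i\}$ of the slab with the following properties. It is subordinate to balls of radius $\rho(z_i)$ around points $z_i$, the $C_1$-dilates of these balls have bounded overlap, and $|\partial^k\theta_i|\lesssim\rho^{-|k|}$.

Let $\zeta_n(t')$ be standard cut-offs, supported in $[s+\frac1n,t-\frac1n]$ and equal to one on $[s+\frac2n,t-\frac2n]$. Uniformly in $n$ and $i$, the function $\zeta_n\theta_iH$ is a bounded multiple of $H(z_i)\rho(z_i)^{d+2}\psi_{z_i}^{\rho(z_i)}$ with $\psi\in\mathcal B$.

Test (2.5) with these functions and sum over $i$. All sums converge, because on the slab $u'$ is bounded and $v$ grows at most exponentially. Since $(\partial_{t'}+\Delta)H=0$, Lemma 3.7 and Corollary 3.3 give

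$$-\iint\zeta_n'\,H\,v\leqslant\iint\zeta_n\,H\,v\,(C-c|u'|^2)+C\iint H\,v\,E\rho^\alpha\,(\rho^{-2}+|u'|^2).$$

As $n\to\infty$, the left-hand side tends to $v(t,x)-(P_{t-s}*v(s))(x)$, and $\zeta_n\to1$. Since $E\rho^\alpha\leqslant c_2^{\alpha/2}$, the terms containing $|u'|^2$ have a non-positive sum if $c_2$ is small.

What remains is at most $CE\iint Hv\rho^{\alpha-2}$. The claim follows from

$$H\rho^{\alpha-2}\lesssim\big((t-t')\wedge(t'-s)\big)^{\frac\alpha2-1}P_{2(t-t')}(x-x').\qquad\square$$

**Proof of Theorem 3.6.** By translation it suffices to consider $x=0$. Take $o=\tilde u_0(0)$ and $\mathsf w(x):=\prod_l\cosh(\nu\ell x_l)$. Then

$$\mathsf w(x)\geqslant2^{-d}e^{\nu\ell|x|},\qquad P_t*\mathsf w=e^{d\nu^2\ell^2t}\,\mathsf w.$$

Define

$$m(t):=e^{-2d\nu^2\ell^2t}\sup_x\frac{\Phi(\tilde u(t,x))}{\mathsf w(x)}.$$

By (1.3), $m(0)\lesssim e^{\nu D_0}$. The function $m$ is finite and continuous, because $\operatorname{dist}(\tilde u(t,x),\tilde u(s,x))$ is continuous and periodic in $x$.

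Lemma 3.8 gives

$$m(t)\leqslant m(s)+CE\,(t-s)^{\alpha/2}\sup_{[s,t]}m.$$

Thus $m$ at most doubles on any interval of length $c_3E^{-2/\alpha}$, for a small constant $c_3$. Iterating and taking logarithms proves the theorem. □

## 3.3. Gradient estimates

In this subsection non-positive curvature suffices.

**THEOREM 3.9.** *Let $R\geqslant1$ and $0<t_0<t_1$. Suppose that*

$$\operatorname{dist}(\tilde u(t,x),\tilde u(t,y))\leqslant R+\ell|x-y|\qquad\forall t\in[t_0,t_1],\ x,y\in\mathbb R^d.$$

*Then for $t\in(t_0,t_1]$*

$$\sup_x|u'(t,x)|\lesssim\beta(t):=\ell+\frac R{\sqrt{t-t_0}}+(RE)^{1/\alpha}.$$

We reduce this to the following classical estimate, which is proved in Section 3.6.

**LEMMA 3.10.** *Let $\bar u\colon[0,\theta]\times\mathbb R^d\to\tilde M$ be a $C^{1,2}$ map with bounded gradient. Suppose that*

$$\Big|\partial_t\bar u-\sum_l\nabla_{\partial_l\bar u}\partial_l\bar u\Big|\leqslant F,\qquad\operatorname{dist}(\bar u(0,x),\bar u(0,y))\leqslant R+\ell|x-y|.$$

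*Then $|\nabla\bar u(\theta,\cdot)|\lesssim\ell+R\,\theta^{-1/2}+F\,\theta^{1/2}$.*

**Proof of Theorem 3.9.** By continuity and periodicity, $|u'|/\beta$ attains its maximum $\mathsf M$ over $(t_0,t_1]\times\mathbb R^d$ at some point $(t,x)$. We show that $\mathsf M$ cannot be large. Set

$$\Lambda:=2\mathsf M\beta(t)=2|u'(t,x)|,\qquad r:=\Lambda^{-1},\qquad\theta:=\mathsf M^\alpha R^2r^2.$$

Then $|u'|\leqslant\Lambda$ at all times in $[\frac12(t_0+t),t]$. By the definition of $\beta$,

$$\delta_r\leqslant\mathsf M^{-\alpha}R^{-1},\qquad r^2\leqslant\mathsf M^{-2}(t-t_0),\qquad\theta\leqslant\mathsf M^{\alpha-2}(t-t_0).$$

If $\mathsf M$ is large, all the cylinders used below therefore lie in that time interval.

Apply Theorem 3.2 with $q=\infty$, $\Phi=1$ and $f=\iota$. It gives $[G^\iota]_{\infty,100Q_r(z)}\lesssim\delta_r$ for every $z$ with time in $[t-\theta-r^2,t]$. By (3.2), the function $w:=u-K_r*\mathcal RG^\iota$ satisfies, at these times,

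$$|u-w|+r|u'-\nabla w|\lesssim\delta_r,\qquad\mathscr Lw=A(w)[\nabla w,\nabla w]+O(\delta_r\Lambda^2).$$

Since $\mathscr Lw=g^\iota+\phi_r*\mathcal RG^\iota$ is Hölder continuous, $w$ is of class $C^{1,2}$.

Put $\bar u:=\pi(w)$. The coefficients are $\pi$-related to themselves, so $\bar u$ solves the harmonic map heat flow with a forcing of size $O(\delta_r\Lambda^2)$. It has a lift within distance $O(\delta_r)$ of $\tilde u$. Lemma 3.10 on $[t-\theta,t]$ gives

$$|\nabla\bar u(t,x)|\lesssim\ell+R\,\theta^{-1/2}+\delta_r\Lambda^2\theta^{1/2}\lesssim\mathsf M^{-\alpha/2}\Lambda.$$

The normal part satisfies $|w-\bar u|\lesssim\delta_r$ and $|\mathscr L(w-\bar u)|\lesssim\Lambda^2$. The interior gradient estimate for the heat equation, at scale $\delta_r^{1/2}r$, gives

$$|\nabla(w-\bar u)(t,x)|\lesssim\delta_r^{1/2}\Lambda\leqslant\mathsf M^{-\alpha/2}\Lambda.$$

Altogether $\Lambda=2|u'(t,x)|\lesssim\mathsf M^{-\alpha/2}\Lambda$. Hence $\mathsf M\lesssim1$. □

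## 3.4. Proof of the a priori estimates

**Proof of Theorem 1.1.** The first bound in (1.4), for $t<T_*$, is Theorem 3.6. It implies the hypothesis of Theorem 3.9, with $R$ replaced by a constant multiple. Letting $t_0\downarrow0$ and using $\ell^2\leqslant R/T$, we find

$$\sup_x|u'(t,x)|\lesssim R\,t^{-1/2}+(RE)^{1/\alpha}.$$

Let $r^{-1}$ be a large constant multiple of the right-hand side. Theorem 3.2 and (3.1) give $[\![U]\!]_{\infty,Q_r(z)}\lesssim1$ for every $z$ at time $t$. For spatial increments with $|h|\leqslant r$, (2.2) and (2.6) then give

$$|u(z+h)-u(z)|\lesssim e_U(z,h)+|h|\,|u'(z)|+\delta_{|h|}\lesssim(|h|/r)^\alpha.$$

For $|h|>r$ the same bound holds because $M$ is bounded. This proves the second bound in (1.4) for $t<T_*$. As $\eta<\alpha$, the blow-up criterion gives $T_*>T$, and $T$ was arbitrary. □

## 3.5. Proofs of Lemmas from Section 3.1

We abbreviate $G_z:=\Pi_zG(z)$.

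**Proof of Lemma 3.4.** We follow the scheme of [CZ21]. Let $\lambda$ be smooth, even in space and supported in $Q_{1/8}(0)$, with integral one. Put

$$s_n:=2^{-n}s,\qquad\rho_n:=\lambda^{s_n}*\lambda^{s_{n+1}},\qquad\check\lambda_n:=\lambda^{s_{n+2}}-\lambda^{s_n},$$

so that $\rho_{n+1}-\rho_n=\lambda^{s_{n+1}}*\check\lambda_n$. Since $G\in\mathcal D^\kappa$, the usual reconstruction bound shows that

$$I_n:=\int\langle G_y-G_z,\rho_n(\cdot-y)\rangle\,\psi_z^s(y)\,\mathrm dy\longrightarrow\langle\mathcal RG-G_z,\psi_z^s\rangle.$$

Moreover,

$$I_{n+1}-I_n=\iint\big\langle(G_y-G_\zeta)+(G_\zeta-G_z),\lambda_\zeta^{s_{n+1}}\big\rangle\,\check\lambda_n(\zeta-y)\,\psi_z^s(y)\,\mathrm dy\,\mathrm d\zeta.$$

By (2.3), the first pairing is $O(\omega_G(y,\zeta-y))$, with $|\zeta-y|\leqslant s_n$. The second is $O(2^{n(2-\alpha)}\omega_G(z,\zeta-z))$, with $|\zeta-z|\leqslant2s$. All these increments are backward.

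In the second term we first integrate in $y$. Since $\check\lambda_n$ annihilates affine functions of space,

$$\Big|\int\check\lambda_n(\zeta-y)\,\psi_z^s(y)\,\mathrm dy\Big|\lesssim4^{-n}s^{-d-2}.$$

These bounds are uniform in $\psi\in\mathcal B_-$. By Minkowski's inequality,

$$r^2\big\|\sup_\psi|I_{n+1}-I_n|\big\|_{L^q(5Q)}\lesssim\big(2^{-n\kappa}+2^{-n\alpha}\big)\Big(\frac sr\Big)^\kappa[G]_{q,100Q}.$$

The term $I_0$ is bounded directly by (2.3) in the same way. Summing over $n$ concludes the proof. □

**Proof of Lemma 3.5.** Let $\mathsf B$ denote the right-hand side of (3.1). Set

$$W_z:=v-\Pi_z\mathcal IG(z),\qquad H_z:=\mathscr LW_z=(\mathcal RG-G_z)+g-\mathsf k*G_z,$$

and $\mathsf h_s(z):=\sup_{\psi\in\mathcal B_-}|\langle H_z,\psi_z^s\rangle|$. Near $z$ we have $|\mathsf k*G_z|\lesssim\|G(z)\|_r$. Hence Lemma 3.4 gives

$$r^2\|\mathsf h_s\|_{L^q(5Q)}\lesssim\mathsf B\qquad\forall s\leqslant4r. \tag{3.6}$$

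Let $J_s:=K_s-K_{s/2}$, which is $s^2$ times a test function at scale $s$. Since $W_z$ is continuous, we have pointwise

$$W_z=\phi_r*W_z+\sum_sJ_s*H_z,$$

where $s$ runs over $r,r/2,r/4,\dots$. Let $v'(z)$ be the sum of the spatial gradients of these terms at $z$.

For backward $h$ with $|h|\leqslant4r$, consider

$$e_0(z,h):=|W_z(z+h)-W_z(z)-v'(z)\cdot h_x|=|\langle\mathbf 1,V(z+h)-\Gamma_{z+h,z}V(z)\rangle|,$$

where $h_x$ is the spatial part of $h$. We estimate it term by term.

- The derivatives of $\phi_r*W_z$ of parabolic order $k$ are bounded on $Q_{4r}(z)$ by $Cr^{-k}\big(r^{-d-2}\int_{Q_{5r}(z)}|v|+r^2\|G(z)\|_r\big)$. This term contributes $O((|h|/r)^2\mathsf B)$ in $L^q(Q)$.
- For $s\geqslant|h|$, Taylor's formula applied to $J_s$ bounds the contribution by $C|h|^2\mathsf h_{2s}(z)$.
- For $s<|h|$, the two terms evaluated at $z$ are bounded by $C|h|\,s\,\mathsf h_s(z)$. In the term evaluated at $z+h$ we replace $H_z$ by $H_{z+h}$. By (2.3),

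$$|J_s*H_z(z+h)|\lesssim s^2\,\mathsf h_s(z+h)+(s/|h|)^\alpha\,|h|^2\,\omega_G(z,h).$$

Summing over $s$ and using (3.6), we obtain

$$\|e_0(\cdot,h)\|_{L^q(Q)}\lesssim\Big(\frac{|h|}r\Big)^2\log\Big(\frac{8r}{|h|}\Big)\,\mathsf B\lesssim\Big(\frac{|h|}r\Big)^\gamma\mathsf B.$$

The same series gives $\|rv'\|_{L^q(Q)}\lesssim\mathsf B$. The pointwise bounds also show that $v'(z)$ is the spatial gradient of $W_z$ at $z$.

It remains to bound the $\boldsymbol X$-component of $Y:=V(z')-\Gamma_{z'z}V(z)$, where $z'=z+h$. Let $h_l$ be the spatial increment of length $|h|$ in direction $l$. Evaluating $\Pi_{z'}Y=\Pi_{z'}V(z')-\Pi_zV(z)$ at $z'+h_l$ gives

$$|h|\,|\langle\boldsymbol X_l,Y\rangle|\lesssim e_0(z,h)+e_0(z',h_l)+e_0(z,h+h_l)+|h|^2\omega_G(z,h).$$

This proves (3.1).

Finally, $w=\phi_r*v+K_r*g$, and therefore

$$W_z-w=-\phi_r*\Pi_z\mathcal IG(z)+\sum_sJ_s*(H_z-g).$$

By Lemma 3.4, the value of the right-hand side at $z$, and $r$ times its gradient there, are $O([G]_{\infty,100Q})$. Also $\mathscr Lw-g=\phi_r*\mathcal RG$, which is controlled by Lemma 3.4 and (2.3). This proves (3.2). □

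## 3.6. Proofs of Lemmas from Sections 3.2 and 3.3

**Proof of Lemma 3.7.** The function $\Phi_0:=\cosh(\nu\operatorname{dist}(\cdot,o))$ is smooth on $\tilde M$ and satisfies $|\nabla\Phi_0|\leqslant\nu\Phi_0$. By Hessian comparison, $\operatorname{Hess}\Phi_0\geqslant\nu^2\Phi_0$.

To control higher derivatives we use the smoothing of [GW73],

$$\Phi_1(y):=\int_{T_y\tilde M}\Phi_0(\exp_y\mathsf v)\,\lambda_\varepsilon(|\mathsf v|)\,\mathrm d\mathsf v,$$

with a non-negative radial mollifier at a small fixed scale $\varepsilon$. Then $\Phi_1\sim\Phi_0$. The kernel of this convolution is lifted from the compact manifold $M$, so $|\nabla^k\Phi_1|\lesssim_k\Phi_1$.

Let $\mathsf c$ be a unit speed geodesic, and let $\mathsf v$ be parallel along it with $|\mathsf v|\leqslant\varepsilon$. The curve $\exp_{\mathsf c}\mathsf v$ has speed $1+O(\varepsilon)$ and covariant acceleration $O(\varepsilon)$, uniformly by compactness. For small $\varepsilon$, the second derivative of $\Phi_0$ along this curve is at least $\frac12\nu^2\Phi_0$. Integrating in $\mathsf v$ gives $\operatorname{Hess}\Phi_1\geqslant\frac12\nu^2\Phi_1$.

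Lift $\pi$ to $\tilde{\mathcal U}$ and set

$$\Phi(y):=\Phi_1(\pi y)\,(1+|y-\pi y|^2).$$

The coefficients are $\pi$-related to themselves, and $A=-\mathrm{II}$ on tangent vectors. For $y\in\tilde M$ we therefore get

$$-A^\Phi(y)[p,p]=\operatorname{Hess}\Phi_1[p^\top,p^\top]+2\Phi_1|p^\perp|^2,$$

where $p^\top$ and $p^\perp$ are the tangential and normal parts of $p$. □

**Proof of Lemma 3.10.** We use the coupling method for harmonic maps, see [Ken88]. Let $B,B'$ be Brownian motions with generator $\Delta$, started at $x,y$ and coupled by reflection. Let $S$ be their meeting time. Up to that time, $|B-B'|$ is a multiple of a one-dimensional Brownian motion. Hence

$$\mathbb P(S>\theta)\lesssim\frac{|x-y|}{\sqrt\theta},\qquad\mathbb E[S\wedge\theta]\lesssim|x-y|\sqrt\theta,\qquad\mathbb E|B_{S\wedge\theta}-B'_{S\wedge\theta}|=|x-y|.$$

Since $\tilde M$ is simply connected with non-positive curvature, the function $(\operatorname{dist}^2+\varepsilon)^{1/2}$ is smooth and convex on $\tilde M\times\tilde M$. It is $1$-Lipschitz in each variable.

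Apply Itô's formula to this function along $(\bar u(\theta-t,B_t),\bar u(\theta-t,B'_t))$ for $t\leqslant S\wedge\theta$. The Hessian term is non-negative, and the remaining drift is at least $-2F$. Letting $\varepsilon\to0$ gives

$$\operatorname{dist}(\bar u(\theta,x),\bar u(\theta,y))\leqslant R\,\mathbb P(S>\theta)+\ell|x-y|+2F\,\mathbb E[S\wedge\theta].$$

Dividing by $|x-y|$ proves the claim. □

# 4. The Stochastic Flow

We take $d=1$ and $\alpha\in(\eta,\frac12)$ close to $\frac12$, and we use the following facts from [BGHZ22].

For suitable mollifications $\xi_\varepsilon$ of the white noise there are smooth stationary admissible models $Z_\varepsilon$, independent of the coefficients. Their counterterms are linear combinations of iterated covariant derivatives of the $\sigma_i$. They converge in probability, locally in time, to a model $Z$, and the solution constructed in [BGHZ22] is the solution associated with $Z$. This model differs from the BPHZ model by a finite deterministic renormalisation, so $|||Z|||_T$ has moments of all orders by [CH16].

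**Proof of Corollary 1.3.** By Lemma 2.2, $Z$ is almost surely geometric. The set of geometric models is closed and invariant under time shifts. On this set, Theorem 1.1 applies to every initial time and every initial condition. We define $\varphi(s,t;u_0)$ as the resulting solution, which gives (i).

Property (ii) follows from uniqueness. So does the identity

$$\varphi(s+r,t+r;u_0,Z)=\varphi(s,t;u_0,\vartheta_rZ),$$

where $\vartheta_r$ is the time shift. It holds for every geometric model, and the law of $Z$ is shift invariant. This is the perfect cocycle property.

On a bounded set $B\subset C^\eta(\mathbb T,M)$, the constants $D_0$ and $\ell$ can be chosen uniformly. The local theory bounds the solutions in $C^\eta$ for a short time, and (1.4) bounds them afterwards. The local Lipschitz estimate can therefore be iterated a bounded number of times to cover $[s,t]$.

Compactness follows from (1.4) and the compact embedding $C^\alpha\subset C^\eta$. The moment bounds follow because the right-hand side of (1.4) is polynomial in $E$. □

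# 5. Blow-up for Flat Targets

The idea is that a steep gradient in one coordinate makes $\sigma(u)$ oscillate. A noise oscillating at the same frequency can then create a steeper gradient in the other coordinate.

**Proof of Proposition 1.4.** In affine coordinates, $M=\mathbb R^2/2\pi\mathbb Z^2$. For $a\in\{1,2\}$ let $a'$ be the other index. We take the four vector fields $\cos(u^{a'})\,\partial_a$ and $\sin(u^{a'})\,\partial_a$, and we group the noises into two complex noises $\zeta_a$. The equation becomes

$$\mathscr Lu^a=\operatorname{Re}\big(e^{-iu^{a'}}\zeta_a\big). \tag{5.1}$$

**Step 1: the solution.** Fix $\theta\in(0,1-\alpha)$ and set $\Lambda_k:=\exp((1+\theta)^k)$ and $t_k:=1-8^{-k}$. Let $\chi_0$ be a smooth cut-off supported in $[-1,1]$ and equal to one on $[-\frac34,\frac34]$. Let $\beta_k\geqslant0$ be a rescaled bump with integral one, supported in $(t_k,t_{k+1})$.

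Define $f_k(t,x):=\beta_k(t)\,x\,\chi_0(2^kx)$, extended periodically in $x$. For a large $k_0$ and $t<1$, set

$$u^a:=\sum_{k\geqslant k_0,\ k\equiv a\bmod2}\Lambda_{k+1}\,P*f_k,\qquad\zeta^k:=\Lambda_{k+1}\,f_k\,e^{iu^{a'}}\quad(k>k_0,\ k\equiv a\bmod2).$$

Then $u$ solves (5.1) classically on $[t_{k_0+1},1)$, with $\zeta_a=\sum_{k\equiv a}\zeta^k$. Its initial condition at time $t_{k_0+1}$ is smooth.

On the support of $f_k$ we have $\partial_xP*f_{k-1}=1+o(1)$, because $8^{-k/2}\ll2^{-k}$. Earlier terms are much smaller, and later ones vanish. Hence

$$\partial_xu^{a'}\in[\Lambda_k/2,\,2\Lambda_k]\qquad\text{on the support of }f_k.$$

In particular, every Hölder norm of $u(t)$ is unbounded as $t\uparrow1$.

**Step 2: the models.** Let $\xi^k\in\mathbb R^4$ be the real noise corresponding to $\zeta^k$, and let $Y^k:=K*\xi^k$. For $\alpha>\frac23$ the trees of negative homogeneity are

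$$\Xi_i,\qquad\boldsymbol X\Xi_i,\qquad\mathcal I_1\Xi_i,\qquad\Xi_i\,\mathcal I\Xi_j,\qquad\mathcal I_1\Xi_i\,\mathcal I_1\Xi_j.$$

An admissible model is determined by its values on these trees and depends continuously on them [Hai14, Proposition 3.31 and Theorem 5.14].

Put $\xi=\sum_{k\leqslant n}\xi^k$, $Y=K*\xi$ and $c_{ij}=\sum_{k\leqslant n}\xi_i^kY_j^k$. Let $Z_n$ be the model that is canonical on the first three trees and has

$$\Pi_z(\Xi_i\,\mathcal I\Xi_j)=\xi_i\,(Y_j-Y_j(z))-c_{ij},\qquad\Pi_z(\mathcal I_1\Xi_i\,\mathcal I_1\Xi_j)=\partial_xY_i\,\partial_xY_j-\tfrac12(c_{ij}+c_{ji}).$$

Evaluating on the diagonal shows that its counterterm is $-c_{ij}\nabla_{\sigma_j}\sigma_i$. So $Z_n$ is geometric by Lemma 2.2.

For our vector fields this counterterm vanishes. Indeed, $c_{ij}=0$ unless $\sigma_i$ and $\sigma_j$ belong to the same index $a$, and in that case $\nabla_{\sigma_j}\sigma_i=0$. Thus $u$ is the solution for $Z_n$ up to time $t_{n+1}$. It remains to show that $Z_n$ converges.

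**Step 3: convergence.** We write $\lessapprox$ for inequalities up to a factor $C^k=\Lambda_k^{o(1)}$. By non-stationary phase, $\xi^k$ has spatial frequencies in $[\Lambda_k/4,4\Lambda_k]$ in absolute value, up to an error smaller than every power of $\Lambda_k^{-1}$. Therefore

$$|\xi^k|+|\partial_tY^k|\lessapprox\Lambda_k^{1+\theta},\qquad|\partial_x^lY^k|\lessapprox\Lambda_k^{\theta-1+l},\qquad|Y^k(z')-Y^k(z)|\lessapprox\Lambda_k^\theta\big(|z'-z|\wedge\Lambda_k^{-1}\big).$$

Testing a function with frequencies of order $\Lambda_k$ at scale $s$ gains a factor $(1+\Lambda_ks)^{-2}$. Hence $\|\xi^k\|_{C^{\alpha-2}}\lessapprox\Lambda_k^{\theta+\alpha-1}$, which is summable. This handles the trees with one noise.

For the trees with two noises, we claim that every term of $Z_k-Z_{k-1}$, tested against $\psi_z^s$, is

$$\lessapprox\Lambda_k^{2\theta}(1+\Lambda_ks)^{-1}\leqslant s^{2\alpha-2}\,\Lambda_k^{2(\theta+\alpha-1)}. \tag{5.2}$$

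We omit component indices, and $j$ now denotes a stage.

- *The terms $\xi^j\,Y^k(z)$ with $j\leqslant k$.* They are $\lessapprox\Lambda_k^{\theta-1}\Lambda_j^{1+\theta}(1+\Lambda_js)^{-1}$, which gives (5.2). The products $\xi^jY^k$ vanish for $j<k$ by causality, and they are cancelled by $c$ for $j=k$.
- *The terms $\xi^k\,(Y^j-Y^j(z))$ with $j<k$.* If $s\leqslant\Lambda_j^{-1}$, we absorb the second factor into the test function. Otherwise we use that the product still has frequencies of order $\Lambda_k$, since $\Lambda_j\leqslant\Lambda_k^{1/(1+\theta)}$. Both cases give the bound $\Lambda_k^{1+\theta}\Lambda_j^\theta\,s\,(1+\Lambda_ks)^{-2}$.
- *The terms $\partial_xY^k\,\partial_xY^j$ with $j<k$.* They have size $\lessapprox\Lambda_k^{2\theta}$ and frequencies of order $\Lambda_k$.
- *The renormalised diagonal term.* For two components $Y,\bar Y$ of $Y^k$ it equals $-\frac12\mathscr L(Y\bar Y)$, up to a negligible error coming from $\mathsf k*\xi^k$. It is bounded pointwise by $\Lambda_k^{2\theta}$. After moving $\mathscr L$ onto the test function, it is also bounded by $\Lambda_k^{2\theta-2}s^{-2}$.

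There are $O(k)$ such terms and $\theta+\alpha<1$, so (5.2) is summable in $k$. Thus $Z_n$ converges to a geometric model $Z$. By continuity in the model, $u$ is the solution for $Z$ on $[t_{k_0+1},1)$, and it blows up at time $1$. □
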